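\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Dob}{\mathrm{Dob}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}

\title[Interfaces and Phase Separation]{Interfaces and Phase Separation in Long-Range Ising Models up to the Critical Temperature}
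\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Phase coexistence in the ferromagnetic Ising model with couplings $J(r)=r^{-\alpha}$ is studied at every $\beta>\beta_c$. The Dobrushin interface is shown to be rigid if $d=3$ and $\alpha<4$, and for every $\alpha>d$ if $d\geq4$. The second case includes the nearest-neighbor model, which therefore has no roughening transition in $d\geq 4$. For $d<\alpha<d+1$, the large deviations of the magnetization profile are given by the fractional perimeter, and the droplet at fixed magnetization in a round box is a ball. For $d=1$ and $1<\alpha<2$, the phase-separating point in a box of radius $L$ is asymptotically Gaussian with variance $L^\alpha/(4\beta m(1-m))$, where $m$ is the spontaneous magnetization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A brief history of interfaces and phase separation}

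In 1972, Dobrushin \cite{Dob} considered the nearest-neighbor Ising model in $d\geq3$ with plus spins on the upper half of the boundary and minus spins on the lower half. He proved that at low temperature the resulting interface is rigid, so that there are Gibbs states which are not translation invariant. In 1975, van Beijeren \cite{vB} obtained rigidity below the critical temperature of the $(d-1)$-dimensional model. What happens between that temperature and the critical one is the roughening problem. The nearest-neighbor interface is expected to become rough in this range if $d=3$, and to remain rigid if $d\geq4$; see \cite{BFL,GG}. We know of no earlier proof of the latter prediction.

In 1992, Dobrushin, Koteck\'y and Shlosman \cite{DKS} proved that fixing the magnetization of the planar model at low temperature produces a single droplet with the Wulff shape. This was extended up to the critical temperature by Ioffe and Schonmann \cite{IS}, and to higher dimensions by Bodineau \cite{Bod} and by Cerf and Pisztora \cite{CP}.

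Much less is known for couplings $r^{-\alpha}$. In one dimension there is a phase transition for $1<\alpha\leq2$, by Dyson \cite{Dys} and Fr\"ohlich and Spencer \cite{FS}, but all Gibbs states are translation invariant \cite{FVV}. In 2014, Cassandro, Merola, Picco and Rozikov \cite{CMPR} found Gaussian fluctuations of order $L^{\alpha/2}$ for the phase-separating point. In 2017, Cassandro, Merola and Picco \cite{CMP} proved that a single droplet forms at fixed magnetization. Both results need $3-\log_23<\alpha<2$, a very low temperature and a large additional nearest-neighbor coupling.

In the same year, Cozzi, Dipierro and Valdinoci \cite{CDV} related the ground states in higher dimensions to the nonlocal minimal surfaces of Caffarelli, Roquejoffre and Savin \cite{CRS}. In 2018, Coquille, van Enter, Le Ny and Ruszel \cite{CELR} excluded Dobrushin states in $d=2$. Recently, Bissacot and Corsini \cite{BC} constructed a low-temperature cluster expansion for $d=1$ and all $1<\alpha\leq2$ without the additional coupling. They list phase separation for the remaining exponents as an open problem.

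Here we treat these questions throughout the ordered phase and in every dimension. No expansion is used.

\subsection{Description of the results}

We take $\alpha\in(d,\infty]$, where $\alpha=\infty$ is the nearest-neighbor model. We fix $\beta>\beta_c$ and write $m\in(0,1)$ for the spontaneous magnetization. The sites are the centers of the unit cells, $\Lat=(\Z+\frac12)^d$, and the Dobrushin boundary condition is $\sgn(x_d)$. Section~\ref{sec:prel} defines the model and collects the classical tools.

In Section~\ref{sec:rigid}, we prove that there is no roughening.

\begin{theorem}\label{thm:rigid}
Suppose that $d=3$ and $3<\alpha<4$, or that $d\geq4$ and $d<\alpha\leq\infty$. For every $\beta>\beta_c$ there is a function $\psi$ with $\lim_{z\to\infty}\psi(z)\geq m$ such that
\[
\langle\sigma_x\rangle^{\Dob}_\Lambda\geq\psi(x_d)
\]
for every finite $\Lambda$ invariant under $x_d\mapsto-x_d$ and every $x\in\Lambda$ with $x_d>0$. In particular, no infinite-volume limit of these measures is translation invariant.
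\end{theorem}

The proof treats each vertical column as a single spin and applies the infrared bound in the horizontal directions. This shows that block magnetizations have a small variance at every height. Near a rough interface they would equal $\pm m$ with a random sign.

In Section~\ref{sec:ldp}, we turn to phase separation. Let $s\coloneqq\alpha-d\in(0,1)$. The \emph{profile at scale $L$} of a configuration is the function $u_L$ on $\R^d$ that equals $\sigma_x$ when $Lr$ lies in the cell of $x$. Profiles on an open set $D$ belong to the space $\cK(D)$ of functions with $|u|\leq1$, which is compact and metrizable in the weak-$*$ topology. Let $D$ be bounded, open and convex, and let $\Lambda_L\coloneqq LD\cap\Lat$ for $L\in\mathbb N$. Define
\[
\cE(u)\coloneqq\frac\beta4\int_D\int_D\frac{(u(r)-u(r'))^2}{|r-r'|^\alpha}\,dr\,dr'\quad\text{if $|u|=m$ a.e.\ in $D$,}
\]
and $\cE(u)\coloneqq\infty$ otherwise. For an exterior profile $g$, define
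\[
h_g(r)\coloneqq\int_{D^c}\frac{g(r')}{|r-r'|^{\alpha}}\,dr',\qquad \cE_g(u)\coloneqq\cE(u)-\beta\int_Dh_gu.
\]

\begin{theorem}\label{thm:ldp}
Let $d\geq1$, $d<\alpha<d+1$ and $\beta>\beta_c$. Suppose that the profiles of the boundary conditions $\eta^L$ converge weakly to $g$ on $D^c$. Then, under $\mu^{\eta^L}_{\Lambda_L}$, the profile $u_L$ satisfies the large deviation principle on $\cK(D)$ with speed $L^{d-s}$ and rate function $\cE_g-\min\cE_g$.
\end{theorem}

Write $\cJ(A,B)\coloneqq\int_A\int_B|r-r'|^{-\alpha}dr\,dr'$, so that $\cJ(E,E^c)$ is the fractional perimeter of $E$. With the plus boundary condition, the rate of a minus droplet $E\subset D$ is
\[
\cW(E)\coloneqq2\beta m^2\cJ(E,E^c)+2\beta m(1-m)\cJ(E,D^c).
\]

\begin{theorem}\label{thm:droplet}
Let $d\geq1$, $d<\alpha<d+1$ and $\beta>\beta_c$. Let $D$ be the unit ball and $B$ the concentric ball of volume $\lambda|D|$, where $0<\lambda<1$. If $M_L\equiv|\Lambda_L|\pmod 2$ and $M_L/|\Lambda_L|\to(1-2\lambda)m$, then
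\[
\lim_{L\to\infty}L^{s-d}\log\mu^+_{\Lambda_L}\Big(\sum_{x\in\Lambda_L}\sigma_x=M_L\Big)=-\cW(B).
\]
Conditionally on this event, $u_L$ converges in probability to $m(1-2\cdot\ind_B)$.
\end{theorem}

For $d=1$ this settles the problem raised in \cite{BC} for all $1<\alpha<2$, at every temperature below the critical one. The endpoint $\alpha=2$ is not covered.

In Section~\ref{sec:clt}, we determine the law of the one-dimensional interface.

\begin{theorem}\label{thm:clt}
Let $d=1$, $1<\alpha<2$, $\beta>\beta_c$ and $\Lambda_L=(-L,L)\cap\Lat$. Under $\mu^{\Dob}_{\Lambda_L}$, the profile at scale $\lfloor L^{\alpha/2}\rfloor$ converges in law in $\cK(\R)$ to $m\sgn(\,\cdot-X)$, where $X$ is a centered Gaussian variable with
\[
\Var X=\frac1{4\beta m(1-m)}.
\]
Moreover, $\langle\sigma_{x_L}\rangle^{\Dob}_{\Lambda_L}\to m\,(2\,\mathbb P(X<t)-1)$ whenever $x_L/L^{\alpha/2}\to t$.
\end{theorem}

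The proof bounds the covariance of the two end spins from below by the FKG inequality, and from above by Theorem~\ref{thm:ldp}. The two bounds match, and this forces Stein's equation for the position of the interface.

\section{Preliminaries}\label{sec:prel}

\subsection{The model}

Let $J_{xy}=J(x-y)=|x-y|^{-\alpha}$ for $x\neq y$, with the Euclidean norm, and let $J(0)=0$. For finite $\Lambda\subset\Lat$ and $\eta\in[-1,1]^{\Lat\setminus\Lambda}$, the measure $\mu^\eta_\Lambda$ gives $\sigma\in\{-1,1\}^\Lambda$ a probability proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}\sigma_x\eta_y\Big).
\]
We extend $\sigma$ by $\eta$ outside $\Lambda$. The superscripts $0$, $\pm$ and $\Dob$ stand for $\eta\equiv0$, $\eta\equiv\pm1$ and $\eta_x=\sgn x_d$. The infinite-volume plus and minus states are $\mu^\pm$, and $m=\mu^+(\sigma_x)$. The critical point $\beta_c$ is the infimum of the $\beta$ with $m>0$.

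\begin{notation}
We write $\langle F\rangle$ for expectations, $\langle F;G\rangle$ for covariances and $(f,g)=\sum_xf_xg_x$. The constants $c,C>0$ may depend on $d$, $\alpha$, $\beta$ and $D$, and may change from line to line.
\end{notation}

\subsection{Three classical tools}

We use the FKG and Griffiths inequalities freely; recall that FKG holds for arbitrary external fields. The deepest input is a theorem of Raoufi, which covers all summable, irreducible, translation-invariant ferromagnetic pair interactions.

\begin{theorem}[\cite{Rao}]\label{thm:raoufi}
At every $\beta$, each translation-invariant Gibbs measure is a convex combination of $\mu^+$ and $\mu^-$.
\end{theorem}

The second tool is Gaussian domination \cite{FSS,FILS}, which we need in only some of the lattice directions. Let $1\leq e\leq d$, let $n$ be even, and let $\T=(\Z/n\Z)^e$. Write sites as $(\xi,z)$, where $\xi\in\T$ and $z$ collects the other $d-e$ coordinates. Put $J^n(\xi,z)\coloneqq\sum_{j\in\Z^e}J(\xi+nj,z)$ and
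\[
(\cL h)(\xi,z)\coloneqq\sum_{\xi',z'}J^n(\xi-\xi',z-z')\big(h(\xi,z')-h(\xi',z')\big).
\]

\begin{lemma}\label{lem:gd}
Consider the Ising measure on $\T\times S$, with $S$ finite, couplings $J^n$ and an external field depending only on $z$. For every real function $h$ on $\T\times S$,
\[
\big\langle e^{\beta(\cL h,\sigma)}\big\rangle\leq e^{\frac\beta2(h,\cL h)}.
\]
\end{lemma}

\begin{proof}
We recall why the argument of \cite{FILS} applies. Regard each column $(\sigma_{(\xi,z)})_{z\in S}$ as one spin. The Gibbs weight is $e^{-\frac\beta2(\sigma,\cL\sigma)}$ times a product of identical one-column factors. Let $Z(h)$ be the partition function with $\sigma-h$ in place of $\sigma$ in the quadratic form only. For $t>0$ and $\zeta\in\R^{d-1}$,
\[
(t^2+|\zeta|^2)^{-\alpha/2}=c\int_{\R^{d-1}}\int_{|k|}^\infty e^{ik\cdot\zeta-\tau t}(\tau^2-|k|^2)^{(\alpha-d)/2}\,d\tau\,dk.
\]
Hence the couplings between the two halves of a reflection of $\T$ through bonds form a positive semidefinite kernel. For $\alpha=\infty$ this is immediate. The Cauchy--Schwarz inequality gives $Z(h)^2\leq Z(h')Z(h'')$, where $h'$ and $h''$ are the two symmetrizations of $h$. By the chessboard estimate, $Z(h)$ is at most a geometric mean of values of $Z$ at functions independent of $\xi$. All those values equal $Z(0)$, and $Z(h)\leq Z(0)$ is the claim.
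\end{proof}

The third tool is the folding inequality of Lebowitz and of Messager and Miracle-Sol\'e \cite{Leb,MMS}. Let $\bar x$ be the reflection of $x$ in the plane $x_d=0$.

\begin{lemma}\label{lem:fold}
Consider a finite Ising system that is symmetric under $x\mapsto\bar x$. Suppose that $J_{xy}\geq J_{x\bar y}\geq0$ and that the fields satisfy $h_x=-h_{\bar x}\geq0$, for distinct $x,y$ in the upper half. Then freezing a symmetric set of spins to their Dobrushin values does not decrease $\langle\sigma_x\rangle$ for $x$ in the upper half.
\end{lemma}

\begin{proof}
Put $t_x=(\sigma_x-\sigma_{\bar x})/2$ and $p_x=(\sigma_x+\sigma_{\bar x})/2$, so that $\langle\sigma_x\rangle=\langle t_x\rangle$. Given $T=\{x:t_x\neq0\}$, the variables $t$ on $T$ and $p$ on its complement are independent ferromagnets, with nonnegative and zero fields respectively. By the Griffiths inequalities, their partition functions are log-supermodular in $T$, and $\langle t_x\rangle_T$ is increasing in $T$. So $T$ satisfies the FKG inequality, and $\langle t_x;t_y\rangle\geq0$. Now send the field on $t_y$ to infinity for each $y$ to be frozen.
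\end{proof}

\section{Rigidity of the Dobrushin interface}\label{sec:rigid}

In this section, we prove Theorem~\ref{thm:rigid}. We first hold the interface in place by a weak gravitational field, as in capillary-wave theory \cite{Wer}. We then prove a variance bound that is uniform in this field.

\subsection{An interface under gravity}

Take $e=d-1$ and let $n$ be a power of $2$. On the cylinder $\T\times(\Z+\frac12)$, consider the configurations that differ from $\eta_{(\xi,z)}=\sgn z$ at finitely many sites, which we call defects. Define
\[
H\coloneqq\sum_{\{x,y\}}J^n(x-y)(\eta_x\eta_y-\sigma_x\sigma_y),\qquad U\coloneqq\sum_{x}x_d(\eta_x-\sigma_x),\qquad M\coloneqq\sum_x(\sigma_x-\eta_x).
\]
For $\varepsilon>0$, let $\nu_{n,\varepsilon}$ be the probability measure proportional to $e^{-\beta H-\varepsilon U}$.

A defect at height $z$ changes $H$ by a bounded amount and adds $2|z|$ to $U$. So $\nu_{n,\varepsilon}$ is well defined, and the number of defects has all exponential moments. The measure is the limit of its restrictions to slabs $|z|\leq P$ with the Dobrushin boundary condition. These satisfy FKG and Lemmas~\ref{lem:gd} and~\ref{lem:fold}. It is also invariant under horizontal translations and under $\sigma_x\mapsto-\sigma_{\bar x}$.

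\begin{lemma}\label{lem:zero}
Under $\nu_{n,\varepsilon}$, the function $z\mapsto\langle\sigma_{(\xi,z)}\rangle$ is odd and nondecreasing. For every $\varepsilon>0$,
\[
\limsup_{n\to\infty}|\T|^{-2}\Var M\leq1.
\]
\end{lemma}

\begin{proof}
Let $(\theta\sigma)_{(\xi,z)}=\sigma_{(\xi,z+1)}$. Flipping the layer just below a flat interface costs no energy, since the fields from above and from below cancel. Thus $H(\theta\eta)=0$, and so $H\circ\theta=H$. A summation by parts gives $U\circ\theta=U+M+|\T|$. Therefore
\[
\langle F\circ\theta^{-1}\rangle=\big\langle Fe^{-\varepsilon(M+|\T|)}\big\rangle
\]
for every bounded $F$. The density on the right is decreasing, so taking $F=\sigma_x$ and using FKG gives the monotonicity. Taking $F=1$ and using the symmetry gives $\langle e^{\pm\varepsilon M}\rangle=e^{\varepsilon|\T|}$. Hence $|M|\geq(1+t)|\T|$ has probability at most $2e^{-\varepsilon t|\T|}$, which gives the variance bound.
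\end{proof}

\subsection{The infrared bound for columns}

On the cylinder, $\cL$ is the Fourier multiplier
\[
\hat\cL(k,q)=\sum_{\xi\in\Z^{d-1}}(1-\cos k\cdot\xi)\sum_{z\in\Z}J(\xi,z)\cos qz,
\]
where $k\in\frac{2\pi}n\Z^{d-1}\cap(-\pi,\pi]^{d-1}$ and $|q|\leq\pi$.

\begin{lemma}\label{lem:symbol}
We have $\hat\cL(k,q)\geq c|k|^2$. If $s=\alpha-d<1$, then also $\hat\cL(k,q)\geq c|k|^2(|k|+|q|)^{s-2}$.
\end{lemma}

\begin{proof}
The case $\alpha=\infty$ is clear. Otherwise $(1+t^2)^{-\alpha/2}$ is a mixture of Gaussians, so its Fourier transform $\phi$ is positive and continuous. For $\xi\neq0$, Poisson summation shows that the inner sum equals $|\xi|^{1-\alpha}\sum_{j\in\Z}\phi(|\xi|(q+2\pi j))$. This is always positive, and it is at least $c|\xi|^{1-\alpha}$ when $|\xi||q|\leq\pi$.

The terms with $|\xi|=1$ give the first bound. They also give the second one when $\varrho\coloneqq\pi/(|k|+|q|)<1$. If $\varrho\geq1$, the terms with $1\leq|\xi|\leq\varrho$ contribute at least
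\[
c\sum_{1\leq|\xi|\leq\varrho}(k\cdot\xi)^2|\xi|^{1-\alpha}\geq c|k|^2\varrho^{2-s}.\qedhere
\]
\end{proof}

Fix a height $z_0\in\Z+\frac12$. For powers of two $\ell,R\leq n$, put
\[
\varphi_\ell(z)\coloneqq(1-|z-z_0|/\ell)_+,\qquad Y_\xi\coloneqq\sum_z\varphi_\ell(z)\sigma_{(\xi,z)}.
\]
Let $V(R,\ell)$ be the variance under $\nu_{n,\varepsilon}$ of the average of $Y_\xi$ over a cube of side $R$ in $\T$. All spin covariances are nonnegative, and $\varphi_\ell\leq\varphi_{2\ell}\leq1$. Hence
\begin{equation}\label{eq:mono}
V(R,\ell)\leq V(R,2\ell),\qquad V(n,\ell)\leq|\T|^{-2}\Var M.
\end{equation}

\begin{proposition}\label{prop:var}
Under the hypotheses of Theorem~\ref{thm:rigid}, $V(\ell,\ell)\leq C+|\T|^{-2}\Var M$, with $C$ independent of $\ell$, $z_0$, $n$ and $\varepsilon$.
\end{proposition}

\begin{proof}
Let $h$ have finite support. The function $\cL h$ sums to zero in each layer. So expanding Lemma~\ref{lem:gd} to second order and letting the slab grow gives
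\[
\big\langle(\cL h,\sigma-\eta)^2\big\rangle\leq\beta^{-1}(h,\cL h).
\]
This extends to square-summable $h$, because $\cL$ is bounded and $\langle\|\sigma-\eta\|_2^2\rangle<\infty$.

Let $G(k)\coloneqq|\T|^{-1}\Var\big(\sum_\xi e^{ik\cdot\xi}Y_\xi\big)$. For $k\neq0$, choose $\cL h$ to be the real and the imaginary part of $e^{ik\cdot\xi}\varphi_\ell(z)$, which is possible by Lemma~\ref{lem:symbol}. Adding the two bounds gives
\begin{equation}\label{eq:ir}
G(k)\leq\frac1{2\pi\beta}\int_{-\pi}^\pi\frac{|\hat\varphi_\ell(q)|^2}{\hat\cL(k,q)}\,dq.
\end{equation}
Note that $\int|\hat\varphi_\ell|^2\leq C\ell$ and $\int q^2|\hat\varphi_\ell|^2\leq C/\ell$.

Let $a_R(k)$ be the squared modulus of the Fourier transform of the uniform probability on a cube of side $R$. Then
\[
V(R,\ell)=\frac1{|\T|}\sum_ka_R(k)G(k),\qquad\frac1{|\T|}\sum_ka_R(k)=R^{1-d},\qquad a_{2R}(k)=a_R(k)\prod_i\cos^2\frac{Rk_i}2.
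\]
Consequently, for $2R\leq n$,
\begin{equation}\label{eq:step}
V(R,\ell)-V(2R,\ell)\leq R^{1-d}\max_{k\neq0}\big[\min(1,R^2|k|^2)\,G(k)\big].
\end{equation}

Suppose first that $d\geq4$. By \eqref{eq:ir} and Lemma~\ref{lem:symbol}, $G(k)\leq C\ell|k|^{-2}$, so \eqref{eq:step} is at most $C\ell R^{3-d}$. Summing over $R=\ell,2\ell,\dots,n/2$ gives $V(\ell,\ell)\leq V(n,\ell)+C\ell^{4-d}$. We conclude by \eqref{eq:mono}.

Suppose now that $d=3$ and $s<1$. Here the vertical window must grow with the horizontal scale. Since $t^{2-s}\leq1+t^2$, we have $(|k|+|q|)^{2-s}\leq\ell^{s-2}(1+2\ell^2|k|^2+2\ell^2q^2)$. The second bound of Lemma~\ref{lem:symbol} therefore yields
\[
G(k)\leq C\ell^{s-1}(1+\ell^2|k|^2)|k|^{-2}.
\]
By \eqref{eq:step} with $R=\ell$ and by \eqref{eq:mono},
\[
V(\ell,\ell)\leq V(2\ell,\ell)+C\ell^{s-1}\leq V(2\ell,2\ell)+C\ell^{s-1}.
\]
The errors are summable over powers of two. Iterating up to $V(n,n)$ and using \eqref{eq:mono} finishes the proof.
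\end{proof}

\subsection{Removing the field}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $n\to\infty$ and then $\varepsilon\to0$ along subsequences. Then $\nu_{n,\varepsilon}$ converges locally to a Gibbs measure $\nu$ at zero field, which is invariant under horizontal translations. By Lemma~\ref{lem:zero}, $\psi(z)\coloneqq\nu(\sigma_{(\xi,z)})$ is odd and nondecreasing. Let $\psi_\infty\geq0$ be its limit at $+\infty$.

Let $\bar\sigma_\ell$ be the average of $Y_\xi/\ell$ over a cube of side $\ell$. Since $\sum_z\varphi_\ell(z)=\ell$, this is a convex combination of spins. By Lemma~\ref{lem:zero} and Proposition~\ref{prop:var}, its variance under $\nu$ is at most $C\ell^{-2}$ at every height $z_0$.

Take a limit point $\bar\nu$ of the Ces\`aro averages of $\nu$ seen from the heights $1,2,3,\dots$. It is a translation-invariant Gibbs measure, and $\bar\nu(\bar\sigma_\ell^2)\leq\psi_\infty^2+C\ell^{-2}$. By Theorem~\ref{thm:raoufi} and Jensen's inequality, $\bar\nu(\bar\sigma_\ell^2)\geq m^2$. Letting $\ell\to\infty$ gives $\psi_\infty\geq m$.

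Finally, fix a finite symmetric $\Lambda$ and $x\in\Lambda$ with $x_d>0$. By Lemma~\ref{lem:fold}, freezing all the spins outside $\Lambda$ can only increase $\nu_{n,\varepsilon}(\sigma_x)$. The frozen measure converges to $\mu^{\Dob}_\Lambda$ as $n\to\infty$ and $\varepsilon\to0$. Hence $\langle\sigma_x\rangle^{\Dob}_\Lambda\geq\psi(x_d)$. By symmetry, the magnetization of any limit state is positive far above the plane and negative far below it.
\end{proof}

\section{Large deviations and the droplet}\label{sec:ldp}

In this section, $s=\alpha-d\in(0,1)$. We first show that only profiles of finite energy have a finite rate. We then compute the rate by flipping macroscopic sets.

\subsection{The cost of a flip}

Put $Q_F(u)\coloneqq\int_F\int_{F^c}u(r)u(r')|r-r'|^{-\alpha}dr'\,dr$. Call a bounded set $F$ \emph{regular} if the $t$-neighborhood of $\partial F$ has volume $O(t)$ as $t\to0$. Bounded convex sets, bounded smooth sets and their intersections are regular.

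\begin{lemma}\label{lem:riemann}
Let $F_L\subset\Lat$ lie within distance $CL$ of the origin, and suppose that the profiles of $\ind_{F_L}$ converge to $\ind_F$ in $L^1$. Suppose also that, for each $w$, at most $C|w|L^{d-1}$ sites $x\in F_L$ have $x+w\notin F_L$. Then $Q_F$ is continuous on $\cK(\R^d)$ and, uniformly in $\sigma\in[-1,1]^\Lat$,
\[
\sum_{x\in F_L,\,y\notin F_L}J_{xy}\sigma_x\sigma_y=L^{d-s}\big(Q_F(u_L)+o(1)\big).
\]
The hypotheses hold for $F_L=LF\cap\Lat$ with $F$ regular.
\end{lemma}

\begin{proof}
The pairs with $|x-y|\leq\delta L$ contribute at most $CL^{d-1}\sum_{0<|w|\leq\delta L}|w|^{1-\alpha}\leq C\delta^{1-s}L^{d-s}$. By Fatou's lemma, the corresponding part of the integral is at most $C\delta^{1-s}$. On the remaining pairs the rescaled kernels converge in $L^1(\R^{2d})$. The kernel of $Q_F$ is thus integrable. It can be approximated in $L^1$ by finite sums of products, which gives the continuity.
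\end{proof}

\subsection{Compactness}

On a compact metric space, every sequence of probability measures has a subsequence that satisfies a large deviation principle at a given speed \cite[Lemma 4.1.23]{DZ}. Let $I$ be the rate function of $u_L$ under the free measure $\mu^0_{\Lambda_L}$ along such a subsequence, at speed $L^{d-s}$.

\begin{lemma}\label{lem:compact}
If $I(u)<\infty$, then $\cE(u)<\infty$.
\end{lemma}

\begin{proof}
Choose an integer $R$ with $D\subset(-R,R)^d$, and consider the Ising measure on the $d$-dimensional torus $\T$ of side $n=4RL$. By Lemma~\ref{lem:riemann}, $\sum_{x\in\Lambda_L,y\notin\Lambda_L}J_{xy}\leq CL^{d-s}$. So $\mu^0_{\Lambda_L}$ is at most $e^{CL^{d-s}}$ times the marginal of the torus measure. Pass to a further subsequence along which the torus profile has a rate function $\tilde I$. By the contraction principle, it is enough to show that $\tilde I(u)<\infty$ implies $u\in H^{s/2}$ and $|u|=m$ a.e.

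Let $\hat\sigma(k)=|\T|^{-1}\sum_x\sigma_xe^{-ik\cdot x}$ for $k=2\pi j/n\in(-\pi,\pi]^d$. With $e=d$, the multiplier of $\cL$ satisfies $\hat\cL(k)=\sum_xJ(x)(1-\cos k\cdot x)\geq c|k|^s$. Let $w$ be even with $0\leq w\leq\frac\beta2\hat\cL$. Write the exponential of a quadratic form as a Gaussian average of exponentials of linear forms, and apply Lemma~\ref{lem:gd}. This gives
\begin{equation}\label{eq:quad}
\Big\langle\exp\Big(\frac{|\T|}2\sum_kw(k)|\hat\sigma(k)|^2\Big)\Big\rangle\leq\prod_{k\neq0}\Big(1-\frac{w(k)}{\beta\hat\cL(k)}\Big)^{-1/2}\leq\exp\sum_{k\neq0}\frac{w(k)}{\beta\hat\cL(k)}.
\end{equation}
For $w=\frac\beta2\hat\cL\,\ind_{|j|\leq K}$, the right side is bounded as $L\to\infty$. Hence $\tilde I(u)\geq c\sum_{|j|\leq K}|j|^s|\hat u(j)|^2$ for every $K$. This proves the first assertion.

For the second one, fix $\delta>0$. Let $\|\cdot\|$ be the normalized $L^2$ norm, and let $\sigma^\ell=\sigma*\rho_\ell$, where $\rho_\ell$ is the uniform probability on a cube of side $\ell$. By the ergodic theorem, the local function $f=(|\sigma^\ell_x|-m)^2$ has $\mu^\pm(f)<\delta^2$ for $\ell$ large. Perturb the interaction by $t$ times the sum of the translates of $f$. The right derivative of the pressure at $t=0$ is the maximum of the mean of $f$ over the translation-invariant Gibbs measures \cite[Chapter 16]{Geo}. By Theorem~\ref{thm:raoufi}, it is less than $\delta^2$. Chernoff's bound gives
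\begin{equation}\label{eq:vol}
\mathbb P\big(\big\||\sigma^\ell|-m\big\|\geq\delta\big)\leq e^{-c(\ell,\delta)L^d}\quad\text{for large $L$.}
\end{equation}

Next let $\Pi_K$ be the projection on the modes $|j|\leq K$, and take $w=c(K/n)^s|\hat\rho_\ell|^2\ind_{|j|>K}$ in \eqref{eq:quad}. Splitting the sum at $|k|=1/\ell$, and using $s<d$ and Parseval's identity, we find
\[
|\T|^{-1}\sum_{k\neq0}|\hat\rho_\ell(k)|^2|k|^{-s}\leq C\ell^{s-d}.
\]
So, for $\ell$ large depending only on $\delta$,
\begin{equation}\label{eq:band}
\mathbb P\big(\|(1-\Pi_K)\sigma^\ell\|\geq\delta\big)\leq\exp\Big(-c(K/n)^sn^d\big(\tfrac12\delta^2-C\ell^{s-d}\big)\Big)\leq e^{-c\delta^2K^sL^{d-s}}.
\end{equation}
Outside the events in \eqref{eq:vol} and \eqref{eq:band}, we have $\||\Pi_K\sigma^\ell|-m\|\leq2\delta$. Moreover, $\Pi_K\sigma^\ell$ differs from the $K$-th partial Fourier sum of the profile by $o(1)$, uniformly in $\sigma$.

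Suppose that $\||u|-m\|>2\delta$. For every large $K$, the $K$-th partial sum of $u$ satisfies the same strict inequality, and so do those of all profiles in a weak neighborhood of $u$. Hence $\tilde I(u)\geq c\delta^2K^s$ for every large $K$, that is, $\tilde I(u)=\infty$.
\end{proof}

\subsection{The rate function}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
We begin with the free measure, extending profiles by zero outside $D$. For a regular $F\subset D$, let $T_F$ change the sign on $F$. It is a homeomorphism of $\cK(D)$. Flipping the spins in $LF$ is a bijection of configurations, and by Lemma~\ref{lem:riemann} it multiplies probabilities by $\exp(-2\beta L^{d-s}(Q_F(u_L)+o(1)))$. Therefore $I(T_Fu)=I(u)+2\beta Q_F(u)$. Expanding the square shows that $\cE$ satisfies the same identity. So, whenever $\cE(u)<\infty$,
\begin{equation}\label{eq:flip}
I(T_Fu)+\cE(u)=I(u)+\cE(T_Fu).
\end{equation}

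Let $u=m(1-2\cdot\ind_E)$ have finite energy. Then $\cE(u)=\beta m^2[\ind_E]$, where $[f]$ is the seminorm $\int_D\int_D|f(r)-f(r')||r-r'|^{-\alpha}$ of $W^{s,1}(D)$. There are regular $F_j\subset D$ with $\ind_{F_j}\to\ind_E$ in $W^{s,1}(D)$. Indeed, approximate $\ind_E$ by smooth functions. The coarea formula and Sard's theorem provide smooth superlevel sets $F_j$, intersected with $D$, that converge to $E$ in measure and satisfy $\limsup[\ind_{F_j}]\leq[\ind_E]$. The lemmas of Fatou and Scheff\'e then give convergence in $W^{s,1}(D)$.

Now $T_{F_j}m\to u$ with $\cE(T_{F_j}m)\to\cE(u)$, and $T_{F_j}u\to m$ with $\cE(T_{F_j}u)\leq\beta m^2[\ind_E-\ind_{F_j}]\to0$. By \eqref{eq:flip} and the lower semicontinuity of $I$,
\[
I(u)\leq I(m)+\cE(u)\qquad\text{and}\qquad I(m)+\cE(u)\leq I(u).
\]
Together with Lemma~\ref{lem:compact} and $\min I=0$, this gives $I=\cE$. The limit does not depend on the subsequence, so the theorem holds for the free measure.

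In general, Lemma~\ref{lem:riemann} shows that $\mu^{\eta^L}_{\Lambda_L}$ is the free measure tilted by $\exp(L^{d-s}(\beta\int_Dh_gu_L+o(1)))$. The theorem follows from Varadhan's lemma, which also gives
\begin{equation}\label{eq:varadhan}
L^{s-d}\log\Big\langle\exp\Big(\beta\sum_{x\in\Lambda_L,\,y\notin\Lambda_L}J_{xy}\sigma_x\eta^L_y\Big)\Big\rangle^0_{\Lambda_L}\longrightarrow-\min\cE_g.\qedhere
\end{equation}
\end{proof}

\subsection{The canonical ensemble}

\begin{proof}[Proof of Theorem~\ref{thm:droplet}]
For $g\equiv1$, a direct computation gives $\cE_g(m(1-2\cdot\ind_E))-\cE_g(m)=\cW(E)$. So $\cW$ is the rate function. Among sets of a given volume, balls minimize $\cJ(E,E^c)$ \cite{AL}. The function $h_1$ is radial and strictly subharmonic in $D$, hence strictly increasing in $|r|$. So $B$ is the only minimizer of $\cJ(E,D^c)=\int_Eh_1$ among the sets $E\subset D$ of volume $\lambda|D|$. Thus it is the only minimizer of $\cW$ among them.

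By compactness and lower semicontinuity, Theorem~\ref{thm:ldp} gives the upper bound with rate $\cW(B)$. It gives a strictly larger rate if the profile is also required to avoid a neighborhood of $m(1-2\cdot\ind_B)$. It remains to prove the lower bound for the exact value $M_L$.

Choose neighborhoods of the constant profile $m$ that shrink so slowly that they have probability at least $\frac12$. Let $\sigma$ have its profile in such a neighborhood. Order the sites by their distance from the origin, and let $T_j$ flip the first $j$ of them. The total spin of $T_j\sigma$ equals $m(|\Lambda_L|-2j)+o(L^d)$, uniformly in $j$, and changes by $\pm2$ at each step. Hence it equals $M_L$ for some $j=(\lambda+o(1))|\Lambda_L|$. By Lemma~\ref{lem:riemann}, this flip multiplies the probability of $\sigma$ by $\exp(-L^{d-s}(\cW(B)+o(1)))$. Each configuration is obtained in this way at most $|\Lambda_L|$ times, which proves the lower bound.
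\end{proof}

\section{Fluctuations of the one-dimensional interface}\label{sec:clt}

In this section, $d=1$ and $s=\alpha-1\in(0,1)$. Let $\mu_N$ be the Dobrushin measure on $N$ consecutive sites, with endpoints $a<b$. We put $L=N/2$ and $\ell=\lfloor L^{\alpha/2}\rfloor$. The origin is placed at the midpoint, which for odd $N$ amounts to a harmless shift of the lattice by $\frac12$.

\subsection{Profiles on intermediate scales}

\begin{lemma}\label{lem:meso}
Every limit in law of $u_\ell$ under $\mu_N$ is almost surely a monotone function with values in $\{-m,m\}$.
\end{lemma}

\begin{proof}
Let $D=(-R,R)$. On $\cK(\R)$, define $\Psi(u)=\cE_g(u|_D)-\min\cE_g$ with $g=u|_{D^c}$. This function is lower semicontinuous. If a closed set is contained in $\{\Psi>0\}$, its probability tends to zero uniformly in the boundary condition outside $\ell D$. Otherwise we could extract a weakly convergent sequence of boundary conditions that contradicts Theorem~\ref{thm:ldp}. Since $\ell=o(L)$, any limit $u$ satisfies $\Psi(u)=0$ almost surely, for every integer $R$.

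So $u=m(1-2\cdot\ind_E)$, and $E$ minimizes
\[
P_R(E)\coloneqq\cJ(E\cap D,E^c)+\cJ(E\setminus D,D\setminus E)
\]
among the sets that agree with it outside $D$, for every $R$. We show that $\ind_E$ is monotone by the argument of Savin and Valdinoci \cite{SV}.

Comparison with $E\setminus D$ gives $P_R(E)\leq CR^{1-s}$. Fix $t\in\R$ and a function $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near the origin. Let $E_\pm$ be the images of $E$ under $r\mapsto r\pm t\zeta(r/R)$. These changes of variables multiply the kernel by $1\pm e(r,r')+O(R^{-2})$ for some function $e$. Hence $P_R(E_+)+P_R(E_-)\leq(2+O(R^{-2}))P_R(E)$. By minimality, $P_R(E_+)\leq P_R(E)+O(R^{-1-s})$. Also
\[
P_R(E\cup E_+)+P_R(E\cap E_+)=P_R(E)+P_R(E_+)-2\cJ(E\setminus E_+,E_+\setminus E).
\]
By minimality again, $\cJ(E\setminus E_+,E_+\setminus E)=O(R^{-1-s})$. Letting $R\to\infty$, we find that for each $t$ one of $E$ and $E+t$ contains the other, up to a null set. So the derivative of a mollification of $\ind_E$ cannot take both signs, and $\ind_E$ is monotone.
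\end{proof}

\subsection{The end of the chain}

Let $Z_N$, $Z_N^+$ and $Z_N^0$ be the Dobrushin, plus and free partition functions on $N$ sites. We normalize each so that the configuration with all $N$ spins plus has weight one. Their logarithms differ by $O(N^{1-s})$, so they have the same exponential growth rate $f$. By symmetry,
\[
\kappa_N\coloneqq\mu_N(\sigma_b=1)=\mu_N(\sigma_a=-1)=Z_{N-1}/Z_N.
\]

\begin{lemma}\label{lem:half}
Let $W$ be an interval of $n$ sites with right endpoint $b$. Impose plus spins to its right and any $\eta$ with values in $[-1,1]$ to its left. As $n\to\infty$, the measure seen from $b$ converges, uniformly in $\eta$, to a measure $\omega$. Moreover, $\kappa_N\to\kappa\coloneqq\omega(\sigma_b=1)=e^{-f}$. There are numbers $\chi_n\to\chi\coloneqq2\kappa(1-m)$ such that, for every $\eta$,
\begin{equation}\label{eq:slope}
\sum_{z\in W}\langle\sigma_b;\sigma_z\rangle^\eta_W\geq\chi_n\qquad\text{and}\qquad\frac{\partial}{\partial\eta_y}\langle\sigma_b\rangle^\eta_W\geq\beta\chi_nJ_{by}\quad\text{for $y$ to the left of $W$.}
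\end{equation}
\end{lemma}

\begin{proof}
By FKG, the measure lies between those with $\eta\equiv-1$ and $\eta\equiv1$. These converge monotonically, to $\omega^-\leq\omega^+$. They give $\sigma_b=1$ the probabilities $Z_{n-1}/Z_n$ and $Z^+_{n-1}/Z_n^+$. Both ratios converge, so both tend to $e^{-f}$. Thus $\tanh(\beta\sum_yJ_{by}\sigma_y)$ has the same mean under $\omega^-$ and $\omega^+$. This function is strictly increasing in every spin other than $\sigma_b$, so a monotone coupling shows that $\omega^-=\omega^+\eqqcolon\omega$.

Conditioning $\omega$ on $\sigma_b=1$ shifts it by one site. Hence its covariances are $\langle\sigma_b;\sigma_y\rangle=2\kappa(\omega(\sigma_{y+1})-\omega(\sigma_y))$ for $y\leq b$. By FKG, $\omega(\sigma_y)\to m$ as $y\to-\infty$. So these covariances sum to $2\kappa(1-m)$. Local convergence and the nonnegativity of covariances give the first bound in \eqref{eq:slope}. The derivative in the second bound equals $\beta\sum_{z\in W}J_{yz}\langle\sigma_b;\sigma_z\rangle$, and $J_{yz}\geq J_{yb}$.
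\end{proof}

\subsection{A translation identity}

Let $(\theta\sigma)_x=\sigma_{x+1}$. The measures $\mu_N(\,\cdot\mid\sigma_a=-1)$ and $\mu_N(\,\cdot\mid\sigma_b=1)$ are both copies of $\mu_{N-1}$, and $\theta$ maps the first to the second. Their densities are $(1-\sigma_a)/2\kappa_N$ and $(1+\sigma_b)/2\kappa_N$. Therefore, for every $F$,
\begin{equation}\label{eq:ward}
\langle F;\sigma_a+\sigma_b\rangle=2\kappa_N\,\langle F\circ\theta-F\mid\sigma_a=-1\rangle.
\end{equation}
Taking $F=\sigma_y$ shows that the mean Dobrushin profile is nondecreasing; it is also odd. Since $\mu_N(\sigma_b=1\mid\sigma_a=-1)=\kappa_{N-1}$, we further have
\begin{equation}\label{eq:ends}
\langle\sigma_a;\sigma_b\rangle=4\kappa_N(\kappa_N-\kappa_{N-1}).
\end{equation}

Let $w$ equal $1$ on $[-1,1]$, vanish outside $[-2,2]$, and be linear in between. Fix an integer $R$ and put
\[
M\coloneqq\sum_yw\Big(\frac y{R\ell}\Big)\sigma_y,\qquad\Delta\coloneqq M\circ\theta-M,\qquad\text{so that }|\Delta|\leq2.
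\]
Below, $N$ is large depending on $R$, and the constants $C$ do not depend on $R$.

Let $W_a$ and $W_b$ be the first and the last $n=\lfloor N/4\rfloor$ sites. Let $\mathcal F_a$ and $\mathcal F_b$ be generated by the spins outside $W_a$ and outside $W_b$ respectively. Define
\[
c_1\coloneqq\frac{\beta\chi_n}{(L+2R\ell)^\alpha},\quad c_2\coloneqq\frac{\beta\chi_n}{N^\alpha},\quad A\coloneqq\langle\sigma_a\mid\mathcal F_a\rangle-c_1M,\quad B\coloneqq\langle\sigma_b\mid\mathcal F_b\rangle-c_1M.
\]
By \eqref{eq:slope} and its mirror image, the functions $A$, $B$ and $B-c_2\sum_{y\in W_a}\sigma_y$ are increasing. By symmetry and FKG,
\[
r_N\coloneqq\langle M;A\rangle=\langle M;B\rangle\geq0.
\]
With $F=M$, the identity \eqref{eq:ward} reads
\begin{equation}\label{eq:wardM}
\langle M;\sigma_a\rangle=c_1\Var M+r_N=\kappa_N\langle\Delta\mid\sigma_a=-1\rangle\leq2.
\end{equation}
Since $c_1\ell^2\to\beta\chi>0$, it follows that $\Var M\leq C\ell^2$.

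\begin{lemma}\label{lem:step}
Every limit in law of $u_\ell$ has the form $m\sgn(\,\cdot-X)$, with $\E X^2\leq C$. Along the corresponding subsequence, $(M/\ell,\Delta)$ converges in law to a pair $(Y_R,\Delta_R)$, both under $\mu_N$ and under $\mu_N(\,\cdot\mid\sigma_a=-1)$. This pair satisfies $|Y_R|\leq2m|X|$, and it equals $(-2mX,2m)$ when $|X|\leq R$.
\end{lemma}

\begin{proof}
Let $u$ be a limit. Spin covariances are nonnegative, so $\Var M\leq C\ell^2$ implies $\Var\int_Iu\leq C$ for every bounded interval $I$. By Lemma~\ref{lem:meso}, $u$ is constant or has a single jump, at a point $X$.

Take $I=[-R,R]$, on which the mean of the integral vanishes, and let $R\to\infty$. This excludes the constant profiles and gives $\E X^2\leq C$. Taking $I=[0,R]$ shows that the value of $u$ near $+\infty$ is deterministic. It equals $m$, because the mean profile is nonnegative on the right.

Up to $o(1)$, the variables $M/\ell$ and $\Delta$ are the integrals of $u_\ell$ against $w(r/R)$ and $-R^{-1}w'(r/R)$. This gives the limit under $\mu_N$. By Lemma~\ref{lem:half}, $\mu_N(\sigma_a=-1\mid\mathcal F_a)\to\kappa$ uniformly, so the conditioning does not change it.
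\end{proof}

\subsection{A sum rule}

Define
\[
\gamma_N\coloneqq\log\frac{\kappa_N}{\kappa_{N-1}},\qquad\Gamma\coloneqq\beta\big[2^\alpha m(1-m)+(1-m)^2\big],\qquad K\coloneqq\frac1{s(1-s)}.
\]

\begin{lemma}\label{lem:lower}
For every $R$, as $N\to\infty$, we have $N^\alpha\gamma_N\geq\Gamma+c\,r_N-CR^{-2}-o(1)$.
\end{lemma}

\begin{proof}
Conditioning first on $\mathcal F_b$ and then on $\mathcal F_a$, we get
\[
\langle\sigma_a;\sigma_b\rangle=c_1\langle\sigma_a;M\rangle+\big\langle\operatorname{Cov}(\sigma_a,B\mid\mathcal F_a)\big\rangle+\langle A+c_1M;B\rangle.
\]
By the conditional FKG inequality and \eqref{eq:slope}, the second term is at least $c_2\chi_n$. By FKG, the third is at least $c_1r_N$. By \eqref{eq:wardM}, Lemma~\ref{lem:step} and Chebyshev's inequality, $\langle\sigma_a;M\rangle\geq2\kappa m-CR^{-2}-o(1)$. Finally, \eqref{eq:ends} gives $\gamma_N\geq\langle\sigma_a;\sigma_b\rangle/4\kappa_N^2$. The main term of $N^\alpha\gamma_N$ is therefore
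\[
\frac{2^\alpha\beta\chi\cdot2\kappa m+\beta\chi^2}{4\kappa^2}=\Gamma.\qedhere
\]
\end{proof}

In particular, $e_N\coloneqq N^\alpha\gamma_N-\Gamma$ satisfies $\liminf e_N\geq0$. We now show that this bound is attained for most $N$.

\begin{lemma}\label{lem:upper}
For each even $N$ one can choose even numbers $N_-\leq N\leq N_+$ such that $N_\pm/N\to1$ and $e_{N_\pm}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Since $\log Z_N=-\sum_{j\leq N}\log\kappa_j$ and $f=-\log\kappa$,
\begin{equation}\label{eq:sumrule}
\log Z_N-Nf=\sum_{j\geq2}\min(j-1,N)\,\gamma_j.
\end{equation}
We bound the left side for $N=2L$, using Theorem~\ref{thm:ldp} with $D=(-1,1)$.

First we compare $Z_N$ with $Z_N^0$. Let $h=h_{\sgn}$. It is odd, and $\int_D|h|=2K(2-2^{1-s})$. Let $u=mv$ have finite energy, and extend $v$ by $\sgn$ outside $D$. Then
\[
\cE_{\sgn}(u)=\beta m^2\int_0^\infty\Big(\int_\R|v(r+t)-v(r)|\,dr-2t\Big)\frac{dt}{t^\alpha}-\beta m(1-m)\int_Dhv.
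\]
The first term is nonnegative, because $\int(v(r+t)-v(r))\,dr=2t$. The Dobrushin boundary fields sum to zero, so $Z_N/Z_N^0$ is the expectation in \eqref{eq:varadhan}. Thus
\begin{equation}\label{eq:dobfree}
\log Z_N\leq\log Z_N^0+2\beta Km(1-m)(2-2^{1-s})L^{1-s}+o(N^{1-s}).
\end{equation}

Next we bound $Z_N^0$. Let $\bar u$ be the periodic extension of the mean spin under $\mu^0_{\Lambda_L}(\,\cdot\mid\sum_x\sigma_x\geq0)$. The zeros of $\cE$ are the constants $\pm m$, so the profile of $\bar u$ converges weakly to $m$. Put $k$ copies of the interval side by side, restrict each to a nonnegative total spin, and apply Jensen's inequality to the couplings between different copies. Letting $k\to\infty$ and then using Lemma~\ref{lem:riemann}, we obtain
\begin{align*}
Nf&\geq\log Z_N^0-\log2+\frac\beta2\sum_{x\in\Lambda_L,\,y\notin\Lambda_L}J_{xy}(\bar u_x\bar u_y-1)\\
&=\log Z_N^0-\beta K(1-m^2)N^{1-s}+o(N^{1-s}).
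\end{align*}
Adding this to \eqref{eq:dobfree} gives $\log Z_N-Nf\leq(\Gamma+o(1))KN^{1-s}$.

On the other hand, $\sum_j\min(j-1,N)j^{-\alpha}\sim KN^{1-s}$. So \eqref{eq:sumrule} yields
\[
\sum_{j\geq2}\min(j-1,N)\,j^{-\alpha}e_j\leq o(N^{1-s}).
\]
Since $\liminf e_j\geq0$, the negative parts contribute $o(N^{1-s})$. Hence $\sum_{N/2\leq j\leq2N}|e_j|=o(N)$, and the lemma follows.
\end{proof}

\subsection{The Gaussian limit}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Consider first a sequence with $e_N\to0$, along which the profile converges to $m\sgn(\,\cdot-X)$. By Lemma~\ref{lem:lower}, $\limsup r_N\leq CR^{-2}$.

Let $\phi$ be smooth, with $0\leq\phi'\leq1$ and $\phi''$ bounded, and put $F=\ell\phi(M/\ell)$. Both $F$ and $M-F$ are increasing. So FKG gives $0\leq\langle F;A+B\rangle\leq2r_N$, and therefore
\[
\big|\langle F;\sigma_a+\sigma_b\rangle-2c_1\langle F;M\rangle\big|\leq2r_N.
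\]
Also $F\circ\theta-F=\phi'(M/\ell)\Delta+O(1/\ell)$. Insert these two facts in \eqref{eq:ward} and use Lemma~\ref{lem:step}. Since $\langle M\rangle=0$ and $M/\ell$ is bounded for fixed $R$, we obtain
\[
\big|\kappa\,\E[\phi'(Y_R)\Delta_R]-\beta\chi\,\E[Y_R\,\phi(Y_R)]\big|\leq CR^{-2}.
\]
Let $R\to\infty$, using dominated convergence, and recall that $\chi=2\kappa(1-m)$. The variable $Y=-2mX$ satisfies
\[
\E[Y\phi(Y)]=\frac m{\beta(1-m)}\,\E[\phi'(Y)].
\]
By linearity, this holds for $\phi(y)=e^{ity}$. It is Stein's equation, so $Y$ is a centered Gaussian variable with variance $m/(\beta(1-m))$. Thus $X$ has the law stated in the theorem.

It remains to treat all even $N$. By Lemma~\ref{lem:fold}, $\mu_N(\sigma_y)$ is nonincreasing in even $N$ for each $y>0$. So the mean profile of $\mu_N$ lies between those of $\mu_{N_+}$ and $\mu_{N_-}$. By Lemma~\ref{lem:upper} and the first part of the proof, both of these converge weakly to $t\mapsto m(2\,\mathbb P(X<t)-1)$, with $X$ Gaussian as above. Hence so does the mean profile of $\mu_N$.

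By Lemma~\ref{lem:step}, every limit of $u_\ell$ is a single upward step, and the law of its position is determined by the mean profile. This proves the convergence in law. The mean profiles are monotone and their limit is continuous, which gives the last assertion.
\end{proof}

\section{Concluding Remarks}

Two ranges of exponents are left open. Theorems~\ref{thm:ldp}--\ref{thm:clt} do not cover $\alpha=d+1$. There the cost of an interface comes equally from all scales, and Lemma~\ref{lem:riemann} fails. In particular, phase separation for $d=1$ and $\alpha=2$ is not settled here.

Theorem~\ref{thm:rigid} says nothing about $d=3$ with $\alpha\geq4$. There the errors in Proposition~\ref{prop:var} are no longer summable over scales, which is consistent with the roughening transition expected for the nearest-neighbor model. It would be interesting to know for which of these exponents the interface does become rough.

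\end{document}
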